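\documentclass[parskip=half]{scrartcl}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\mf}{\mathfrak}
\newcommand{\mc}{\mathcal}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Lic}{\Delta_{\mathrm{Lic}}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{Einstein Dehn filling of quaternionic hyperbolic and higher rank cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

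\begin{document}
\maketitle

\begin{abstract}
We extend the Dehn filling theorem of Thurston, Anderson and Bamler to quaternionic hyperbolic and Cayley hyperbolic manifolds, and to locally symmetric spaces of higher rank with cusps of Heisenberg type: every sufficiently long filling carries an Einstein metric. The cusps are closed by a cohomogeneity one deformation of the symmetric metric. In rank one this gives infinitely many closed Einstein manifolds of bounded volume and generic holonomy whose fundamental groups are infinite and have property~(T). In higher rank the fillings have finite fundamental group.

\emph{Keywords: Einstein manifolds, Dehn filling, locally symmetric spaces, cohomogeneity one}\par
\emph{MSC classification: 53C25, 53C35, 22E40.}
\end{abstract}

\tableofcontents

\section{Introduction}

Dehn filling is one of the few general procedures that produce closed Einstein manifolds of negative scalar curvature. Thurston \cite{Thu} showed that all sufficiently long fillings of a cusped hyperbolic three-manifold are hyperbolic. This fails in higher dimensions, but Anderson \cite{And06} and Bamler \cite{Bam12} proved that the long fillings of a real hyperbolic manifold with toral cusps still carry Einstein metrics. According to the recent account in \cite{CR26}, the only other known construction of closed negative Einstein manifolds that are neither K\"ahler nor locally homogeneous uses branched covers \cite{FP20,HJ24}. It also starts from real hyperbolic geometry.

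This raises the problem of Einstein Dehn filling for the other locally symmetric spaces. The group of a complex hyperbolic cusp has cyclic center, so that the long fillings along the center are orbifolds. They are K\"ahler--Einstein \cite{BG22}, while Di Cerbo and Golla \cite{DG21} showed that the analogue of Anderson's theorem for manifolds fails in real dimension four. For quaternionic and Cayley hyperbolic cusps the center has rank three and seven, respectively, and a single manifold has infinitely many smooth fillings. K\"ahler methods do not apply to these, and the cusps cannot be closed with non-positive curvature \cite{HS96}. To our knowledge, no such filling was known to be Einstein, and the same is true for non-Hermitian symmetric spaces of higher rank.

In this article we solve the problem in the remaining cases of rank one and for a class of spaces of higher rank. The starting point is an idea of Cort\'es, R\"oser and Thung \cite{CRT21}. They deform the symmetric metric of $\mathrm{SU}(2,n)/\mathrm{S}(\mathrm U(2)\times\mathrm U(n))$ through cohomogeneity one Einstein metrics which remain invariant under $\mathrm{SU}(1,n-1)\ltimes \mathrm{Heis}_{2n+1}$, up to covering, and then divide by a lattice in that group. Their deformation keeps the cusp and changes the end of infinite volume. We use the same kind of symmetry for the opposite purpose: our deformation is asymptotic to the symmetric metric at the end of infinite volume, and replaces the cusp by a disc bundle.

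The relevant cusps are those associated with the highest restricted root. We call them Heisenberg cusps (Definition~\ref{def:cusps}). A slope is a non-trivial central unipotent element of the cusp group, and $M(\gamma)$ denotes the filling of $M$ along a choice $\gamma=(\gamma_j)$ of one slope in each cusp (Definition~\ref{def:filling}). It is a closed manifold if all $\gamma_j$ are primitive, and a closed orbifold otherwise. Our main result is the following.

\begin{thm}\label{thm:main}
Let $X$ be an irreducible symmetric space of non-compact type which is not a real or complex hyperbolic space, with $\Ric=-\lambda g$. Let $M=\Gamma\backslash X$ have Heisenberg cusps. If all slopes $\gamma_j$ are sufficiently long, then $M(\gamma)$ carries a metric $g_\gamma$ with $\Ric(g_\gamma)=-\lambda g_\gamma$.

These metrics have uniformly bounded curvature. As the lengths of the slopes tend to infinity, $g_\gamma$ converges smoothly to the locally symmetric metric on compact subsets of $M$, and $\vol(M(\gamma),g_\gamma)\to\vol(M)$.
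\end{thm}

Every non-compact quaternionic or Cayley hyperbolic manifold of finite volume has a finite cover with Heisenberg cusps. In this case the fillings have the following properties.

\begin{thm}\label{thm:rankone}
Let $X=\mathbb H\mathrm H^n$, $n\ge2$, or $X=\mathbb O\mathrm H^2$, and let $M=\Gamma\backslash X$ have Heisenberg cusps. For all sufficiently long primitive slopes:
\begin{enumerate}[\upshape(i)]
\item $\pi_1M(\gamma)$ is infinite and has Kazhdan's property \textup{(T)};
\item $M(\gamma)$ admits no metric of non-positive sectional curvature;
\item the restricted holonomy group of $g_\gamma$ is $\mathrm{SO}(\dim X)$.
\end{enumerate}
Infinitely many pairwise non-isomorphic groups $\pi_1M(\gamma)$ occur.
\end{thm}

In particular, the fillings of a quaternionic hyperbolic manifold converge to a quaternionic K\"ahler manifold, but are not quaternionic K\"ahler themselves.

In higher rank, Heisenberg cusps occur for example in quotients of $\mathrm{SL}(3,\R)/\mathrm{SO}(3)$ and $\mathrm{SL}(3,\C)/\mathrm{SU}(3)$. In the second case there are again infinitely many primitive slopes. Filling now removes almost all of the fundamental group.

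\begin{thm}\label{thm:higherrank}
In Theorem~\ref{thm:main}, suppose that $X$ has rank at least two. Then the orbifold fundamental group of $M(\gamma)$ is finite. Moreover, $X$ is a smooth pointed limit of closed simply connected Einstein manifolds with uniformly bounded curvature.
\end{thm}

The gluing follows the scheme of Anderson and Bamler. Their model is the explicit toral black hole, whose invariant deformations can be written down. We have no such formula for our models, and the main work is to prove their existence and non-degeneracy. The latter follows from an identity which expresses the linearized Einstein operator on invariant tensors as a sum of squares.

The paper is organized as follows. Section~\ref{sec:prelim} describes the cusps and collects formulas for the Einstein equation. In Section~\ref{sec:model} we construct the cohomogeneity one metrics and show that they have no bounded invariant infinitesimal deformations. In Section~\ref{sec:quotients} we attach their quotients to $M$ and prove the three theorems.

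\section{Preliminaries}\label{sec:prelim}

\subsection{Heisenberg cusps and their fillings}

Throughout, $X=G/K$ is as in Theorem~\ref{thm:main}, where $G$ is the identity component of the isometry group. Let $\mf g=\mf k\oplus\mf p$ be the Cartan decomposition, with involution $\vartheta$. Let $\mf a\subset\mf p$ be maximal abelian and let $\theta$ be the highest restricted root. We scale the metric so that $|\theta|=2$, and denote by $D\in\mf a$ the unit vector with $\theta(D)=2$. The eigenspaces of $\ad D$ form a grading $\mf g=\mf g_{-2}\oplus\dots\oplus\mf g_2$, in which $\mf g_2$ is the root space of $\theta$. Put
\begin{gather*}
\mf v=\mf g_1,\qquad \mf z=\mf g_2,\qquad \mf n=\mf v\oplus\mf z,\qquad N=\exp\mf n,\qquad Z=\exp\mf z,\\
p=\dim\mf v,\qquad q=\dim\mf z,\qquad \rho=p+2q,\qquad \lambda=p+4q.
\end{gather*}
Here $p>0$, because $X$ is not real hyperbolic. We also write $D$ for the derivation $\ad D|_{\mf n}$, so that $\tr D=\rho$ and $\tr D^2=\lambda$.

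Let $\mathsf B$ be the multiple of the Killing form which induces the metric on $\mf p$. We equip $\mf n$ with $\ip UV=-\frac12\mathsf B(U,\vartheta V)$. For $\zeta\in\mf z$ and $U,V\in\mf v$, set $I_\zeta U=\frac12[\zeta,\vartheta U]$. From the invariance of $\mathsf B$ and $[\zeta,\vartheta\zeta]=-4|\zeta|^2D$ one obtains
\begin{equation}\label{eq:Htype}
\ip{[U,V]}{\zeta}=2\ip{I_\zeta U}{V},\qquad I_\zeta^2=-|\zeta|^2.
\end{equation}
Thus $\mf n$ is of Heisenberg type with center $\mf z$, compare \cite{KS16}.

Let $\mf b$ be the orthogonal complement of $D$ in $\mf p\cap\mf g_0$. It acts faithfully on $\mf n$ by symmetric derivations. These vanish on $\mf z$, so they anticommute with the $I_\zeta$ and are trace-free. Let $L\subset G$ be the subgroup which fixes $D$ and every element of $\mf z$. Then $L=(L\cap K)\exp\mf b$, and $B=L/(L\cap K)$ is a symmetric space of non-positive curvature. In rank one, $B$ is a point.

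A path $g_t$ of $(L\cap K)$-invariant inner products on $\mf n$ defines an $L\ltimes N$-invariant metric of cohomogeneity one,
\begin{equation}\label{eq:ansatz}
g=dt^2+g_B+g_t(\Ad_l^{-1}\cdot,\Ad_l^{-1}\cdot),\qquad (t,[l],n)\in\R\times B\times N,
\end{equation}
where the last term is extended left-invariantly over $N$. In the horospherical coordinates $(t,[l],n)\mapsto nl\exp(-tD)K$, the metric of $X$ has this form with $g_t^0=\ip{e^{tD}\cdot}{e^{tD}\cdot}$. Its Einstein constant is $-\tr D^2=-\lambda$.

\begin{mydef}\label{def:cusps}
Let $\Gamma\subset G$ be a torsion-free non-uniform lattice. We say that $M=\Gamma\backslash X$ has \emph{Heisenberg cusps} if it is obtained by attaching finitely many ends $\Gamma_j\backslash\{t\le0\}$ to a compact manifold with boundary, where
\begin{enumerate}[\upshape(i)]
\item $\Gamma_j$ is a cocompact lattice in $L\ltimes N$ and $\Gamma_j\cap N$ is a lattice in $N$;
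\item the image $\Lambda_j$ of $\Gamma_j$ in $L$, which is then a cocompact lattice, is torsion-free.
\end{enumerate}
\end{mydef}

\begin{rem}
Let $\Gamma$ be a neat arithmetic lattice of $\Q$-rank one whose proper rational parabolic subgroups have Lie algebra conjugate to $\mf g_0\oplus\mf n$. By reduction theory \cite{Bor69}, $\Gamma\backslash X$ has Heisenberg cusps. (A cusp group acts on $\mf z$ orthogonally and preserves a lattice, so it acts trivially by neatness.) Up to finite index this includes all non-uniform lattices for $\mathbb H\mathrm H^n$ and $\mathbb O\mathrm H^2$, as these are arithmetic.

For examples of higher rank, take the special unitary group of an isotropic ternary Hermitian form for a quadratic extension $F/E$. If $E=\Q$ and $F$ is real, this gives lattices in $\mathrm{SL}(3,\R)$, with $q=1$. If $E$ is imaginary quadratic, it gives lattices in $\mathrm{SL}(3,\C)$, with $q=2$. Hermitian forms of signature $(2,2)$ and Witt index one over an imaginary quadratic field give cusps modeled on $\mathrm{SU}(1,1)\ltimes\mathrm{Heis}_5$, as in \cite{CRT21}.
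\end{rem}

\begin{mydef}\label{def:filling}
A \emph{slope} is a non-trivial element $\gamma_j$ of the lattice $\Gamma_j\cap Z\cong\Z^q$. Its \emph{length} is $|\gamma_j|=|\log\gamma_j|$. The circle $\exp(\R\log\gamma_j)/\langle\gamma_j\rangle$ acts on $\Sigma_j=\Gamma_j\backslash\{t=0\}$. The \emph{Dehn filling} $M(\gamma)$ is obtained by replacing the $j$-th end by $(\Sigma_j\times\mathbb D^2)/S^1$ for every $j$. We write $|\gamma|=\min_j|\gamma_j|$.
\end{mydef}

If $\gamma_j$ is the $k$-th power of a primitive element of $\Gamma_j\cap Z$, then by (ii) all stabilizers of the circle action equal $\Z_k$. Hence $M(\gamma)$ has local group $\Z_k$ along the core $\Sigma_j/S^1$, and it is smooth away from the cores. Its orbifold fundamental group is the quotient of $\Gamma$ by the normal closure of the slopes.

\subsection{The linearized Einstein equation}

We identify vectors with one-forms and two-tensors with matrices in an orthonormal frame. Let $\delta=-\dv$, so that $2\delta^*\xi$ is the Lie derivative of $g$ along $\xi$, and let $\beta=\delta+\frac12d\tr$. Our sign convention makes $R_{abab}$ a sectional curvature. The Lichnerowicz Laplacian on symmetric two-tensors is $\Lic=\nabla^*\nabla+W_R$. If $R=\sum_\alpha P_\alpha\otimes P'_\alpha\in S^2\Lambda^2$, then
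\begin{equation}\label{eq:weitz}
\ip{W_Rh}{h}=2\ip{\Ric\circ h}{h}-2\sum R_{abcd}h_{ac}h_{bd}=\sum_\alpha\ip{[P_\alpha,h]}{[P'_\alpha,h]}.
\end{equation}
Set
\[
\mc L=\Lic+2\lambda,\qquad \mc E=\mc L-2\delta^*\beta .
\]
Then $\frac12\mc E$ is the linearization of $g\mapsto\Ric(g)+\lambda g$. If $\Ric=-\lambda g$, we have the standard identities \cite{Bes87,Biq00}
\begin{equation}\label{eq:bianchi}
\mc E\delta^*=0,\qquad\beta\mc E=0,\qquad 2\beta\delta^*=\nabla^*\nabla+\lambda,\qquad \tr\mc Lh=(\nabla^*\nabla+2\lambda)\tr h.
\end{equation}

\begin{lem}[\cite{Koi78}]\label{lem:koiso}
On a closed manifold of non-positive curvature, $\int\ip{\Lic h}{h}\ge2\int\ip{\Ric\circ h}{h}$. On a quotient of $X$ of finite volume, $\mc Lh=0$ has no non-zero bounded solution.
\end{lem}

\begin{proof}
Integration by parts gives $\int|\nabla h|^2+\frac12\ip{W_Rh}{h}=\int|d^\nabla h|^2+|\delta h|^2\ge0$. Let $h_a$ be the eigenvalues of $h$ and $K_{ab}$ the sectional curvatures in an eigenbasis. It follows that
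\[
\int\ip{\Lic h}{h}\ge\frac12\int\ip{W_Rh}{h}=\int2\ip{\Ric\circ h}{h}-\frac12\sum_{a,b}K_{ab}(h_a+h_b)^2,
\]
which proves the first claim.

In the second case the derivatives of $h$ are bounded by elliptic estimates on $X$, so the same integration by parts is valid. It shows that $K_{ab}(h_a+h_b)^2=0$ for all $a,b$. Thus the eigenspaces of $h$ in $\mf p$ satisfy $[\mf p_s,\mf p_{s'}]=0$ unless $s+s'=0$. If $s\ne0$ is an eigenvalue, then $\mf p_s\oplus\mf p_{-s}$ commutes with its orthogonal complement, and so equals $\mf p$ by irreducibility. Both summands are abelian, hence $\dim X\le2\operatorname{rank}X$. This happens only for the hyperbolic plane.
\end{proof}

\subsection{Metrics invariant under the nilpotent group}

We first omit the factor $B$ and consider metrics $dt^2+g_t$ on $I\times N$, where $I$ is an interval. Invariant tensors are regarded as functions of $t$. A prime denotes $\nabla_{\partial_t}$ and a dot denotes the derivative in a fixed basis of $\mf n$. Let $A=\frac12g_t^{-1}\dot g_t$ and $H=\tr A$, and let $w>0$ satisfy $w'=Hw$.

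Since $N$ is unimodular, an invariant vector field $\xi$ has divergence $(w\,dt(\xi))'/w$. We may therefore integrate by parts with respect to $w\,dt$. An invariant symmetric tensor $k$ which is \emph{tangential}, meaning that $k(\partial_t,\cdot)=0$, satisfies
\begin{equation}\label{eq:div}
(\dv k)(\partial_t)=-\ip Ak,\qquad(\dv k)(U)=\tr(k\ad_U),\quad U\in\mf n.
\end{equation}
The second expression vanishes whenever $k$ commutes with $D$. For an invariant vector field $\xi=f(t)\partial_t+U(t)$ we have
\begin{equation}\label{eq:gauge}
2\delta^*\xi=2f'dt^2+dt\otimes\dot U+\dot U\otimes dt+2fA-\ad_U-\ad_U^*.
\end{equation}
The Ricci tensor is given by
\begin{equation}\label{eq:ricci}
\Ric(\partial_t,\partial_t)=-H'-|A|^2,\qquad\Ric(\partial_t,U)=\tr(A\ad_U),\qquad\Ric|_{\mf n}=r-A'-HA,
\end{equation}
where $r$ is the Ricci endomorphism of $(N,g_t)$. Let $\mu\in\mf n^*\otimes\mf n^*\otimes\mf n$ be the bracket and put $k\cdot\mu=k\mu(\cdot,\cdot)-\mu(k\cdot,\cdot)-\mu(\cdot,k\cdot)$. Then, see \cite{Lau09},
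\begin{equation}\label{eq:moment}
\ip rk=\tfrac14\ip{k\cdot\mu}{\mu}.
\end{equation}
We define a non-negative operator $J$ on tangential symmetric tensors by
\[
\ip{Jk}{k}=\big|[A,k]\big|^2+\tfrac12|k\cdot\mu|^2.
\]
Its kernel consists of the symmetric derivations which commute with $A$. By \eqref{eq:moment}, $\tr Jk=-2\ip rk$.

\begin{lem}\label{lem:linear}
Suppose that $\Ric=-\lambda g$. If $k$ is invariant and tangential, with trace $\psi$, then
\[
(\mc Ek)(\partial_t,\partial_t)=-\psi''-2\ip{A}{k'},\qquad(\mc Ek)|_{\mf n}=-k''-Hk'-\psi'A+Jk.
\]
\end{lem}

\begin{proof}
Consider the metrics $g_te^{sk}$. The first variation of $A$ is $\frac12(k'+[A,k])$, and that of $A'=\dot A$ is $\frac12(k''+[A',k]-[A,[A,k]])$. Up to conjugation by $e^{sk/2}$, the endomorphism $r$ varies as if $\mu$ were replaced by $e^{sk/2}\cdot\mu$. By \eqref{eq:moment}, the variation of $r$ therefore pairs with a symmetric tensor $\tilde k$ to give $\frac14\ip{k\cdot\mu}{\tilde k\cdot\mu}$. Now $\mc Ek$ is twice the variation of the Ricci endomorphism, and it is symmetric. The formulas follow by taking symmetric parts in the variation of \eqref{eq:ricci}.
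\end{proof}

\section{A cohomogeneity one deformation of the symmetric metric}\label{sec:model}

\subsection{Collapsing a central circle}

Fix a unit vector $\zeta\in\mf z$ and put $m=q-1$. With respect to $\mf n=\mf v\oplus(\mf z\cap\zeta^\perp)\oplus\R\zeta$ we consider
\begin{equation}\label{eq:abc}
g_t=b(t)^2\ip\cdot\cdot|_{\mf v}+a(t)^2\ip\cdot\cdot|_{\mf z\cap\zeta^\perp}+c(t)^2\ip\cdot\cdot|_{\R\zeta}.
\end{equation}
Set $u=a^2/b^4$ and $v=c^2/b^4$. By \eqref{eq:Htype} and \eqref{eq:moment}, $r$ acts on the three summands by $-2(mu+v)$, $pu$ and $pv$. For functions of $t$ we write $\Delta f=(wf')'/w$. The tangential part of the Einstein equation for $dt^2+g_t$ is then
\begin{equation}\label{eq:tangential}
\Delta\log b=\lambda-2(mu+v),\qquad\Delta\log a=\lambda+pu,\qquad\Delta\log c=\lambda+pv.
\end{equation}
If $m=0$, we keep $a$ as an auxiliary function. The path $g_t^0$ corresponds to $b=e^t$ and $a=c=e^{2t}$. It defines an Einstein manifold $Y_0=\R\times N$, the Damek--Ricci space of $\mf n$.

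\begin{prop}\label{prop:existence}
There are smooth functions $a,b,c$ on $\R$, depending only on $p$ and $q$, and a number $\sigma>\rho$ with the following properties.
\begin{enumerate}[\upshape(i)]
\item $a$ and $b$ are even and positive. The function $c$ is odd, positive for $t>0$, and $c'(0)>0$.
\item The metric $dt^2+g_t$ on $(0,\infty)\times N$ satisfies $\Ric=-\lambda g$.
\item As $t\to\infty$, the functions $e^{-t}b-1$, $e^{-2t}a-1$, $e^{-2t}c-1$ and all their derivatives are $O(e^{-\sigma t})$.
\end{enumerate}
\end{prop}

\begin{proof}
We take as unknowns $w=b^pa^mc$, $x=\frac12\log u$ and $y=\frac12\log v$. They determine $a,b,c$ through
\begin{equation}\label{eq:recover}
b^\rho=we^{-mx-y},\qquad a=b^2e^x,\qquad c=b^2e^y.
\end{equation}
The system \eqref{eq:tangential} is equivalent to
\begin{equation}\label{eq:system}
\begin{aligned}
w''&=\big((p+q)\lambda-p(mu+v)\big)w,\\
\Delta x&=(p+4m)u+4v-\lambda,\\
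\Delta y&=4mu+(p+4)v-\lambda.
\end{aligned}
\end{equation}
At $t=0$ we impose $w=0$, $w'=1$, $wx'=0$ and $wy'=1$. We put $z=y-\log w$, so that $wz'=0$ at $t=0$.

\emph{Step 1: finite intervals.} Fix $t_1>2$ and impose $x(t_1)=y(t_1)=0$. Let $u_*=\lambda/(p+4m)>1$. Given continuous functions $u,v\colon[0,t_1]\to[0,u_*]$, regard \eqref{eq:system} as linear equations, first for $w$ and then for $x$ and $y$. The coefficient of $w$ lies between $p\lambda$ and $(p+q)\lambda$. Hence $w$ is increasing and $w\ge t$, and integration gives $|x'|,|z'|\le Ct$ with $C=C(p,q)$. The map
\[
(u,v)\longmapsto\big(\min(e^{2x},u_*),\ \min(w^2e^{2z},u_*)\big)
\]
is therefore continuous and compact in the uniform norm. By Schauder's theorem it has a fixed point.

We apply the maximum principle to this fixed point four times in succession, using $\lambda=p+4m+4$. At $t=0$ we use that $wx'=0$ and $y\to-\infty$.
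\begin{itemize}
\item Where $e^{2x}>u_*$ we have $\Delta x\ge0$. Hence $e^{2x}\le u_*$.
\item Where $x<y$ we have $\Delta(x-y)=p(u-v)\le0$. Hence $y\le x$.
\item Where $x<0$ we have $\Delta x\le\lambda(u-1)\le0$. Hence $x\ge0$.
\item Where $y>0$ we have $\Delta y\ge0$. Hence $y\le0$.
\end{itemize}
So the truncation has no effect, and $v=e^{2y}\le1\le u=e^{2x}\le u_*$.

\emph{Step 2: the limit $t_1\to\infty$.} Let $v_*=p/(2p+8)$. Where $v\le v_*$ we have
\[
\Delta y\le-pu_*+(p+4)v_*\le-p/2.
\]
If $y'\le0$ at such a point, then $y$ decreases from there on, contradicting $y(t_1)=0$. So $y'>0$ on $\{v\le v_*\}$, and this set is an interval starting at $0$. On it, $0<wy'\le1-pt^2/4$. It follows that $v\ge v_*$ on $[2,t_1]$. In particular $z(2)$ is bounded independently of $t_1$. By the Arzel\`a--Ascoli theorem we obtain a solution on $[0,\infty)$ which satisfies the same bounds.

\emph{Step 3: regularity at $t=0$.} Extend $x$, $z$ and $\hat w=w/t$ as even functions, and suppose that they are of class $C^j$, $j\ge0$. Then so are $u$ and $v$. Hence $w\in C^{j+2}$ and $\hat w\in C^{j+1}$. Moreover $F=\Delta x$ is of class $C^j$ by \eqref{eq:system}, and
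\[
x'(t)=\frac{t}{\hat w(t)}\int_0^1s\,\hat w(st)F(st)\,ds
\]
shows that $x\in C^{j+1}$. The same argument applies to $z$. By induction all three functions are smooth, and \eqref{eq:recover} gives (i).

In particular $H'+|A|^2$ is bounded near $t=0$. By \eqref{eq:ricci} and \eqref{eq:tangential} we have $\Ric+\lambda g=\phi\,dt^2$ for a function $\phi(t)$ which is bounded near $0$. The contracted Bianchi identity says that $w^2\phi$ is constant. Thus $\phi=0$, which proves (ii).

\emph{Step 4: asymptotics.} On $[2,\infty)$ the functions $x$ and $y$ are bounded, and $H$ lies between two positive constants. Write $\limsup u=1+\epsilon_1$ and $\liminf v=1-\epsilon_2$ as $t\to\infty$, where $\epsilon_i\ge0$. There is a sequence tending to infinity along which $x\to\limsup x$, $x'\to0$ and $\limsup x''\le0$, and an analogous sequence for $-y$. Evaluating \eqref{eq:system} along them gives
\[
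(p+4)\epsilon_2\le4m\epsilon_1\le(p+4m)\epsilon_1\le4\epsilon_2 .
\]
Hence $\epsilon_1=\epsilon_2=0$, that is, $x,y\to0$. Now \eqref{eq:system} implies that $x',y'\to0$ and $H'+H^2\to(p+q)\lambda-pq=\rho^2$, so that $H\to\rho$.

The functions $(x,y,x',y',H)$ thus solve an autonomous system and converge to an equilibrium. The eigenvalues of the linearization there are $-2\rho$ and the roots of
\[
s^2+\rho s=2p,\qquad s^2+\rho s=2\lambda.
\]
They are real and non-zero, and the negative ones are smaller than $-\rho$. By the stable manifold theorem the convergence is $O(e^{-\sigma t})$ for some $\sigma>\rho$, with all derivatives. By \eqref{eq:recover}, $b'/b=1+O(e^{-\sigma t})$. A rescaling $(b,a,c)\mapsto(sb,s^2a,s^2c)$, which preserves (i) and (ii), now gives (iii).
\end{proof}

Let $\ell_0=2\pi/c'(0)$. Divide $[0,\infty)\times N$ by the central element $\exp(\ell_0\zeta)$ and collapse the orbits of $\exp(\R\zeta)$ at $t=0$. By (i), the result is a smooth complete Einstein manifold, which we denote by $Y_\zeta$. We keep the normalization $w'(0)=1$. Then $wA$ tends to the orthogonal projection onto $\R\zeta$ as $t\to0$. For $q=1$, an explicit model of this kind is given by the Calabi ansatz, see \cite{BG22,FHJ21}.

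\subsection{The second variation}

The identity \eqref{eq:squares} below was suggested by the dimensional reduction of Perelman's entropy, see \cite{Lot10}. Over a fixed weighted one-dimensional base, the reduced functional is concave in the metric of the nilpotent fiber. Our proof is a direct computation.

\begin{prop}\label{prop:positive}
Let $h$ be a smooth $N$-invariant symmetric two-tensor on $Y_\zeta$. Suppose that $h$ and its derivatives are $O(e^{-\sigma t})$ for some $\sigma>\rho$. Then $\int_0^\infty\ip{\mc Lh}{h}\,w\,dt\ge0$, with equality only if $h=0$.
\end{prop}

\begin{proof}
We may assume that Proposition~\ref{prop:existence} holds with the same $\sigma$. Integrals without limits are taken over $(0,\infty)$ with respect to $w\,dt$. Note that $w=O(e^{\rho t})$.

\emph{Change of gauge.} Write $h=\nu\,dt^2+dt\otimes\eta+\eta\otimes dt+h_0$, with $\eta$ and $h_0$ tangential. The components of $h$ in a frame parallel along $\partial_t$ are smooth on $[0,\infty)$. Let $e_\zeta$ be the unit vector in the direction of $\zeta$. At $t=0$ the group $\exp(\R\zeta)$ rotates the plane spanned by $\partial_t$ and $e_\zeta$. Invariance of $h$ therefore gives $\eta=0$ and $h_0(e_\zeta,e_\zeta)=\nu$ at $t=0$. Define
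\[
f(t)=-\frac12\int_0^t\nu\,ds,\qquad U(t)=\int_t^\infty\eta\,ds\in\mf n,\qquad\kappa=\int_0^\infty\nu\,ds,\qquad\xi=f\partial_t+U.
\]
The vector field $\xi$ is bounded. By \eqref{eq:gauge}, the tensor
\[
k=h+2\delta^*\xi+\kappa D=h_0+2fA+\kappa D-\ad_U-\ad_U^*
\]
is tangential. Its components are smooth up to $t=0$, where $k(e_\zeta,e_\zeta)=2\kappa$. Since $A-D$ and $2f+\kappa$ are $O(e^{-\sigma t})$, so are $k$ and its derivatives.

The tensor $D$ is the variation of the metric under a family of automorphisms of $N$. Hence $\mc ED=0$ and $\mc Ek=\mc Eh$. We abbreviate
\[
\psi=\tr k,\qquad\tau=\tr h,\qquad e=\tr\mc Eh,\qquad\mc G=\mc Eh-\tfrac12e\,g.
\]
By \eqref{eq:bianchi}, $\mc G$ is divergence-free. As $w\,\mc G(\xi,\partial_t)$ vanishes at $0$ and at infinity, we get
\begin{equation}\label{eq:Gh}
\int\ip{\mc G}{h}=\int\ip{\mc G}{k}-\kappa\int\ip{\mc G}{D}.
\end{equation}

\emph{Boundary terms.} Consider the functions
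\[
P_0=w\big(\ip Ak+\psi'\big),\qquad P_1=w\ip{k'}{k}+\psi P_0,\qquad P_2=w\big(\ip{k'}{D}+\psi\ip AD\big)-\rho P_0.
\]
Lemma~\ref{lem:linear} gives $e=-2\big(\psi''+H\psi'+\ip{A}{k'}+\ip rk\big)$. We also have $(wA)'=w(\lambda+r)$, $D'=0$, $JD=0$ and $\ip rD=0$. Using the lemma once more, we find
\begin{align*}
P_0'&=w\big(\lambda\psi-\tfrac12e\big),\\
P_1'&=w\big(|k'|^2+\ip{Jk}{k}+\psi'^2+\lambda\psi^2-\psi e-\ip{\mc G}{k}\big),\\
P_2'&=-w\ip{\mc G}{D}.
\end{align*}
All three functions tend to zero at infinity, because $\sigma>\rho$. At $t=0$ we have
\[
P_0=2\kappa,\qquad P_1=2\kappa\psi(0),\qquad P_2=2\psi(0)-2\rho\kappa.
\]
The terms containing $\psi(0)$ cancel in \eqref{eq:Gh}, and we obtain
\begin{equation}\label{eq:Gh2}
\int\ip{\mc G}{h}=2\rho\kappa^2+\int|k'|^2+\ip{Jk}{k}+\psi'^2+\lambda\psi^2-\psi e.
\end{equation}

\emph{Completing the squares.} Pair $\mc Lh=\mc Eh+2\delta^*\beta h$ with $h-\frac12\tau g$, and note that $\delta(h-\frac12\tau g)=\beta h$. The trace of the same equation is $e=\nabla^*\nabla\tau+2\lambda\tau+2\delta\beta h$. Integration by parts yields
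\begin{align*}
\int\ip{\mc Lh}{h}&=\int\ip{\mc G}{h}+\tfrac12\tau'^2+\lambda\tau^2+2|\beta h|^2,\\
\int\psi e&=\int\psi'\tau'+2\lambda\psi\tau+2\ip{d\psi}{\beta h}.
\end{align*}
Together with \eqref{eq:Gh2}, this gives
\begin{equation}\label{eq:squares}
\begin{aligned}
\int\ip{\mc Lh}{h}=2\rho\kappa^2+\int\Big(&|k'|^2+\ip{Jk}{k}+\tfrac12(\psi'-\tau')^2\\
&+\lambda(\psi-\tau)^2+\tfrac12|d\psi-2\beta h|^2\Big).
\end{aligned}
\end{equation}
If the right-hand side vanishes, then $\kappa=0$ and $k'=0$. Hence $k=0$ by decay, and then $\tau=0$ and $\beta h=0$. So $h=-2\delta^*\xi$ and $\delta h=0$, which implies $\int|h|^2=-2\int\ip{\delta h}{\xi}=0$.
\end{proof}

In a frame parallel along $\partial_t$, the operator $\mc L$ acts on invariant tensors as $-\partial_t^2-H\partial_t+V(t)$, where $V(t)$ is symmetric. On $Y_0$ we have $H=\rho$ and $V$ is a constant $V_0$. On $Y_\zeta$ we have $H\to\rho$ and $V(t)\to V_0$ as $t\to\infty$. The next lemma is closely related to the computations of indicial roots and cusp deformations in \cite{Biq00,Bam15}.

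\begin{lem}\label{lem:indicial}
We have $V_0\ge0$. Every element of $\ker V_0$ is a symmetric derivation of $\mf n$ which commutes with $D$ and is orthogonal to $D$.
\end{lem}

\begin{proof}
Let $V_0h_1=\epsilon h_1$ with $\epsilon\le0$. Choose $s\in\C$ with $s(s-\rho)=\epsilon$ and $\operatorname{Re}s\ge\rho/2$. Call a complex invariant tensor on $Y_0$ \emph{homogeneous} if it is $e^{-st}$ times a tensor parallel along $\partial_t$. Then $h=e^{-st}h_1$ is homogeneous and $\mc Lh=0$.

On homogeneous one-forms, $\nabla^*\nabla+\lambda$ acts as $\lambda-\epsilon$ plus a non-negative matrix, so it is injective. By \eqref{eq:bianchi} we have $\beta\mc L=(\nabla^*\nabla+\lambda)\beta$. Hence $\beta h=0$ and $\mc Eh=0$.

Decompose $h$ as in the preceding proof, and let $\xi=\frac{\nu}{2s}\partial_t+(s+D)^{-1}\eta$. By \eqref{eq:gauge}, $k=h+2\delta^*\xi$ is homogeneous and tangential. Since $A=D$, Lemma~\ref{lem:linear} gives
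\[
s\psi=2\ip Dk,\qquad(J-\epsilon)k+s\psi D=0.
\]
Pairing the second equation with $D$ gives $s\psi(\lambda-\epsilon/2)=0$. Thus $\psi=0$, $\ip Dk=0$ and $Jk=\epsilon k$. As $J\ge0$, either $k=0$, or $\epsilon=0$ and $k$ is a derivation commuting with $D$. In both cases $\beta k=0$ by \eqref{eq:div}. Therefore $(\nabla^*\nabla+\lambda)\xi=0$, so $\xi=0$ and $h=k$.
\end{proof}

\subsection{The Levi factor}

Insert the path $g_t$ of Proposition~\ref{prop:existence} into \eqref{eq:ansatz}. Since $L$ fixes $\mf z$, we obtain a smooth complete metric on
\[
X_\zeta=B\times Y_\zeta,
\]
on which $L\ltimes N$ acts isometrically with cohomogeneity one. It is not a product metric unless $B$ is a point. The fibers $Y$ of the projection to $B$ are isometric to $Y_\zeta$. The discussion below applies equally to $X=B\times Y_0$.

The tangent bundle splits orthogonally as $TY\oplus TB$. Let $e_i$ and $e_a$ be orthonormal frames of the two summands, and identify $e_a$ with an element of $\mf b$. The shape operators of the fibers are $S_a=-\ad e_a|_{\mf n}$, extended by zero on $\partial_t$. Their matrices do not depend on $g_t$. For fixed $t$, an $N$-invariant tensor is a section of a homogeneous bundle over $B$. We denote the canonical connection of this bundle by $\nabla^B$.

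\begin{prop}\label{prop:splitting}
The manifold $X_\zeta$ satisfies $\Ric=-\lambda g$. On $N$-invariant tensors of $X$ or $X_\zeta$, the operator $\mc L$ preserves the decomposition $S^2TY\oplus(TY\otimes TB)\oplus S^2TB$, and acts on the three summands as
\[
\mc L^Y+\mc K_1,\qquad(\nabla^Y)^*\nabla^Y+\lambda+\mc K_2,\qquad(\nabla^Y)^*\nabla^Y+2\lambda+\mc K_3.
\]
The $\mc K_i$ are Laplace type operators on $B$, independent of $t$ and of the path $g_t$. On a closed quotient $\Lambda\backslash B$, $\Lambda\subset L$, they satisfy $\mc K_2\ge0$, $\mc K_3>-2\lambda$ and
\begin{equation}\label{eq:K1}
\int\ip{\mc K_1h}{h}=\int|\nabla^Bh|^2+\sum_a\Big(\big|[S_a,h]\big|^2+2\ip{S_a}{h}^2\Big).
\end{equation}
\end{prop}

\begin{proof}
We compute over the base point of $B$. Choose an $N$-invariant frame there which is parallel along $\partial_t$, and extend it by the action of $\exp\mf b$. The connection form $\omega$ satisfies $\omega(e_a)=0$ over the base point, and $\omega(e_i)=C_i+T_i$. Here $C_i=C_i(t)$ are the connection matrices of $Y$, and $T_i\in TY\wedge TB$ is given by $T_ie_a=S_ae_i$. Since $[e_a,e_i]=-S_ae_i$, the curvature satisfies $R(e_a,e_i)=\omega(S_ae_i)$. By pair symmetry,
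\begin{equation}\label{eq:curvature}
R=R^Y-\sum_i\big(C_i\otimes T_i+T_i\otimes C_i+T_i\otimes T_i\big)+R_0,
\end{equation}
where $R_0\in S^2(\Lambda^2TY\oplus\Lambda^2TB)$. The tensor $R_0$ has three parts: the Gauss term $-\sum_a\big((S_a)_{ik}(S_a)_{jl}-(S_a)_{il}(S_a)_{jk}\big)$, the curvature $F_{ab}=-[S_a,S_b]$ of $\nabla^B$ on $TY$ together with its transpose, and the curvature of $B$.

The terms of \eqref{eq:curvature} containing $C_i$ contribute only to $\Ric(e_a,e_i)$. By the Codazzi equation these components are given by $\dv^YS_a$. This vanishes by \eqref{eq:div}, because $A$ is scalar on $\mf v$ and $\tr S_a=0$. The Ricci contraction of $R_0-\sum T_i\otimes T_i$ does not depend on $g_t$. Since $X$ and $Y_0$ both have Einstein constant $-\lambda$, it equals $0$ on $TY$ and $-\lambda$ on $TB$. Hence $X_\zeta$ is Einstein, and
\begin{equation}\label{eq:RicB}
\Ric^B(e_a,e_b)=-\lambda\delta_{ab}+\ip{S_a}{S_b}.
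\end{equation}

On an invariant tensor $h$, the derivatives along $N$ contribute $\sum_i|[C_i+T_i,h]|^2$ to $\ip{\nabla^*\nabla h}{h}$. By \eqref{eq:weitz}, all terms involving $T_i$ cancel against the middle sum in \eqref{eq:curvature}. Therefore
\[
\Lic=\Lic^Y+\mc K,\qquad\mc K=(\nabla^B)^*\nabla^B+W_{R_0}.
\]
Both operators preserve the three summands. The operator $\Lic^Y$ acts on them as on two-tensors, one-forms and functions of $Y$. This gives the stated formulas, with $\mc K_i$ the restrictions of $\mc K$.

On $S^2TY$ only the Gauss term of $R_0$ acts, and \eqref{eq:weitz} gives \eqref{eq:K1}. For a $TY$-valued one-form $\eta=(\eta_a)$ on $B$, the same formula gives
\[
\ip{W_{R_0}\eta}{\eta}=\Ric^B(\eta,\eta)+\sum_{a,b}\Big(|S_b\eta_a|^2+2\ip{F_{ab}\eta_a}{\eta_b}\Big).
\]
The Bochner formula for the exterior derivative $d$ coupled to $\nabla^B$ absorbs the Ricci term and one copy of the term with $F_{ab}$. As in \cite{MM63}, we are left with
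\[
\int\ip{\mc K_2\eta}{\eta}=\int|d\eta|^2+|d^*\eta|^2+\frac12\sum_{a,b}|S_a\eta_b-S_b\eta_a|^2+\Big|\sum_aS_a\eta_a\Big|^2\ge0.
\]
Finally, $\mc K_3$ is the Lichnerowicz Laplacian of $B$. Since $\mf b$ acts faithfully on $\mf n$, equation \eqref{eq:RicB} shows that $\Ric^B>-\lambda$. Lemma~\ref{lem:koiso} now gives $\mc K_3>-2\lambda$.
\end{proof}

The exclusion of complex hyperbolic space enters only through the following algebraic fact. Here $\mf m$ denotes the centralizer of $\mf a$ in $\mf k$.

\begin{thm}[\cite{CC18}]\label{thm:CC}
Let $\mf g$ be a non-compact real simple Lie algebra, not isomorphic to $\mf{so}(n,1)$ or $\mf{su}(n,1)$. Then every derivation of its Iwasawa nilpotent subalgebra which preserves all restricted root spaces has the form $\ad W$ with $W\in\mf m\oplus\mf a$.
\end{thm}

We can now prove that the models are non-degenerate.

\begin{thm}\label{thm:nondeg}
Let $\Lambda\subset L$ be a torsion-free cocompact lattice. On $X$ and on $X_\zeta$, every bounded $\Lambda\ltimes N$-invariant solution of $\mc Lh=0$ vanishes.
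\end{thm}

\begin{proof}
By Proposition~\ref{prop:splitting} the equation reads $h''+Hh'=\mc V(t)h$, where $\mc V(t)$ is a self-adjoint Laplace type operator on $\Lambda\backslash B$. On $X$ it is a constant operator $\mc V_0$. On $X_\zeta$, the difference $\mc V(t)-\mc V_0$ is a bundle endomorphism which tends to zero as $t\to\infty$.

We claim that $\mc V_0>0$. On the second and third summands this follows from the bounds on $\mc K_2$ and $\mc K_3$. On the first, $\mc V_0=V_0+\mc K_1\ge0$ has discrete spectrum, so it suffices to show that its kernel is trivial. Let $k$ be a value of an element of the kernel, moved to the base point by $L$. By Lemma~\ref{lem:indicial} and \eqref{eq:K1}, $k$ is a symmetric derivation of $\mf n$ which commutes with $\ad(\R D\oplus\mf b)$ and is orthogonal to it. The Lie algebra generated by $\R D\oplus\mf b$ contains $\mf a$ and the sum $\mf n_0$ of the positive root spaces in $\mf g_0$. Extending $k$ by zero on $\mf n_0$ therefore gives a derivation of the Iwasawa subalgebra $\mf n_0\ltimes\mf n$ which preserves the root spaces. By Theorem~\ref{thm:CC} and the symmetry of $k$, we have $k\in\ad\mf a|_{\mf n}$. As $k$ is also orthogonal to this space, $k=0$. This proves the claim.

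Consequently there is $\epsilon>0$ such that $\mc V(t)\ge\epsilon$, for all $t$ on $X$ and for large $t$ on $X_\zeta$. In this range the bounded function $f(t)=\|h(t)\|_{L^2(\Lambda\backslash B)}$ satisfies $f''+Hf'\ge\epsilon f$ wherever it is positive. On $X$, comparison with arbitrarily small multiples of $\cosh st$, for small $s>0$, gives $f=0$.

On $X_\zeta$, the functions $e^{st}$ and $e^{-\sigma t}$ are supersolutions for large $t$, provided that $s>0$ and $\sigma-\rho>0$ are small. Comparing $f$ with $Ce^{-\sigma t}+\epsilon'e^{st}$ and letting $\epsilon'\to0$ gives $f=O(e^{-\sigma t})$. By elliptic estimates, $h$ and its derivatives are $O(e^{-\sigma t})$ pointwise. Now integrate $\ip{\mc Lh}{h}=0$ over $(0,\infty)\times\Lambda\backslash B$ with weight $w$. By Proposition~\ref{prop:splitting}, and Proposition~\ref{prop:positive} applied on each fiber, every one of the three components of $h$ makes a positive contribution unless it vanishes. Hence $h=0$.
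\end{proof}

\section{Quotients and closed Einstein manifolds}\label{sec:quotients}

\subsection{Einstein metrics on the fillings}

Let $\gamma_j$ be a slope. Put $\zeta_j=\log\gamma_j/|\gamma_j|$ and define $d_j$ by $e^{2d_j}=|\gamma_j|/\ell_0$. For $d\in\R$, the isometry $\exp(-dD)$ of $X$ adds $d$ to the coordinate $t$ and acts on $N$ by the automorphism $e^{-dD}$. Let $\Gamma_j^d$ be the conjugate of $\Gamma_j$ by this isometry. The $j$-th end of $M$ is then identified with $\Gamma_j^{d_j}\backslash\{t\le d_j\}$, and $\gamma_j$ corresponds to $\exp(\ell_0\zeta_j)$.

It follows that $\Gamma_j^{d_j}/\langle\exp(\ell_0\zeta_j)\rangle$ acts properly discontinuously and isometrically on $X_{\zeta_j}$. The quotient of $\{t\le d_j\}\subset X_{\zeta_j}$ is the disc bundle of Definition~\ref{def:filling}. On $d_j-1\le t\le d_j$ we interpolate between $g_t$ and $g_t^0$ with a fixed cutoff function. This defines a metric $\hat g_\gamma$ on $M(\gamma)$, which converges to the locally symmetric metric on compact subsets of $M$ as $|\gamma|\to\infty$. By Propositions~\ref{prop:existence} and~\ref{prop:splitting},
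\begin{equation}\label{eq:error}
\|\Ric(\hat g_\gamma)+\lambda\hat g_\gamma\|_{C^k}\le C_k|\gamma|^{-\sigma/2}\qquad\text{for all }k.
\end{equation}

The spaces $X_\zeta$ have bounded geometry, uniformly in $\zeta$. Indeed, $L\ltimes N$ acts cocompactly on each set $\{t\le t_0\}$, and for large $t$ the metric is close to that of $X$. Fix $\alpha\in(0,1)$. We define H\"older norms on $(M(\gamma),\hat g_\gamma)$ by lifting to $X$ or to $X_{\zeta_j}$. The Schauder estimate
\begin{equation}\label{eq:schauder}
\|h\|_{C^{2,\alpha}}\le C\big(\|\mc Lh\|_{C^{0,\alpha}}+\|h\|_{C^0}\big)
\end{equation}
then holds with a constant independent of $\gamma$.

\begin{prop}\label{prop:inverse}
For all sufficiently large $|\gamma|$, the operator $\mc L\colon C^{2,\alpha}\to C^{0,\alpha}$ of $\hat g_\gamma$ is invertible, and the norm of its inverse is bounded independently of $\gamma$.
\end{prop}

\begin{proof}
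The operator is elliptic and self-adjoint. By \eqref{eq:schauder} it suffices to prove a uniform bound $\|h\|_{C^0}\le C\|\mc Lh\|_{C^{0,\alpha}}$. If this fails, there are fillings with $|\gamma^i|\to\infty$, tensors $h_i$ and points $x_i$ such that
\[
|h_i(x_i)|=\|h_i\|_{C^0}=1,\qquad\|\mc Lh_i\|_{C^{0,\alpha}}\to0.
\]
The $h_i$ are bounded in $C^{2,\alpha}$. We pass to subsequences without further mention.

Suppose first that the $x_i$ stay in a compact subset of $M$. Then the $h_i$ converge to a non-zero bounded solution of $\mc Lh=0$ on $M$, contradicting Lemma~\ref{lem:koiso}. So we may assume that $x_i$ lies in the $j$-th disc bundle for a fixed $j$, at a height $t_i$ with $d_j^i-t_i\to\infty$.

We use two properties of the groups $\Gamma_j^d$ as $d\to\infty$. First, $e^{-dD}$ contracts $N$ and commutes with $L$. Hence every element of $\Lambda_j\ltimes N$ is a limit of elements of $\Gamma_j^d$. Second, a fixed compact subset of $B\times N$ meets every orbit of $\Gamma_j^d$, for all $d\ge0$.

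Suppose that $t_i\to\infty$. Lift $h_i$ and apply $\exp(t_iD)$, so that $x_i$ moves to height $0$ and the group becomes $\Gamma_j^{d}$ with $d=d_j^i-t_i$. The metrics converge on compact sets to that of $X$, by Proposition~\ref{prop:existence}(iii). The lifts of $x_i$ can be chosen in a fixed compact set. The lifted tensors therefore converge in $C^2_{\mathrm{loc}}$ to a non-zero bounded solution of $\mc Lh=0$ on $X$, which is invariant under $\Lambda_j\ltimes N$. This contradicts Theorem~\ref{thm:nondeg}.

Suppose finally that $t_i$ is bounded. We may assume that $\zeta_j^i\to\zeta$. In exponential coordinates on $N$, rotations of $\mf z$ which send $\zeta_j^i$ to $\zeta$ and tend to the identity give diffeomorphisms $X_{\zeta_j^i}\to X_\zeta$. Under these, the metrics and the actions of $L\ltimes N$ converge smoothly on compact sets. As before, we obtain a non-zero bounded $\Lambda_j\ltimes N$-invariant solution, now on $X_\zeta$. This again contradicts Theorem~\ref{thm:nondeg}.
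\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\hat g=\hat g_\gamma$. We work in the Bianchi gauge \cite{Biq00}, and consider
\[
\Phi(h)=\Ric(\hat g+h)+\lambda(\hat g+h)+\delta^*_{\hat g+h}\beta_{\hat g}h .
\]
Then $\Phi(h)=\Phi(0)+\frac12\mc Lh+\mc Q(h)$. Since the lifted metrics have uniformly bounded geometry,
\[
\|\mc Q(h_1)-\mc Q(h_2)\|_{C^{0,\alpha}}\le C\big(\|h_1\|_{C^{2,\alpha}}+\|h_2\|_{C^{2,\alpha}}\big)\|h_1-h_2\|_{C^{2,\alpha}}
\]
on a ball of fixed radius, with $C$ independent of $\gamma$. By \eqref{eq:error} and Proposition~\ref{prop:inverse}, for large $|\gamma|$ the map $h\mapsto-2\mc L^{-1}(\Phi(0)+\mc Q(h))$ is a contraction of a ball of radius $O(|\gamma|^{-\sigma/2})$. Its fixed point solves $\Phi(h)=0$. By elliptic regularity, $h$ is smooth and tends to zero in every $C^k$ as $|\gamma|\to\infty$.

Set $g_\gamma=\hat g+h$, which has negative Ricci curvature for large $|\gamma|$. Apply $\beta_{g_\gamma}$ to the equation $\Phi(h)=0$. This shows that $\xi=\beta_{\hat g}h$ satisfies $\nabla^*\nabla\xi-\Ric(\xi)=0$ with respect to $g_\gamma$. Hence $\xi=0$, and $g_\gamma$ is Einstein.

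The curvature bound and the convergence on compact sets hold for $\hat g_\gamma$, and so for $g_\gamma$. On the $j$-th disc bundle, the volume density of $\hat g_\gamma$ is at most a fixed multiple of that of the cusp. The volumes therefore converge by dominated convergence.
\end{proof}

\subsection{Fundamental groups and holonomy}

\begin{proof}[Proof of Theorem~\ref{thm:rankone}]
Here $L$ is compact, so $\Gamma_j\subset N$. The lattice $\Gamma$ has property (T) by a theorem of Kostant, see \cite{BHV08}, and so does its quotient $\bar\Gamma=\pi_1M(\gamma)$. Moreover, $\Gamma$ is hyperbolic relative to the $\Gamma_j$. We use Osin's theorem \cite{Osi07}: if the subgroups $\langle\gamma_j\rangle$ avoid a certain finite subset of $\Gamma\setminus\{1\}$, then the groups $\bar\Gamma_j=\Gamma_j/\langle\gamma_j\rangle$ embed in $\bar\Gamma$, and $\bar\Gamma$ is hyperbolic relative to them. This applies to all long slopes and proves (i).

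The group $\bar\Gamma_j$ is a lattice in $N/\exp(\R\zeta_j)$, which is non-abelian because $q\in\{3,7\}$. Solvable subgroups of the fundamental group of a closed non-positively curved manifold are virtually abelian. This proves (ii), compare \cite{HS96}.

Suppose that (iii) fails along a sequence with $|\gamma|\to\infty$. The scalar curvature is non-zero. By Berger's theorem we may therefore assume that all $g_\gamma$ are locally reducible, locally K\"ahler, locally symmetric, or locally quaternionic K\"ahler. The first two properties would pass to the limit $X$, which has neither of them. The third is excluded by (ii). The fourth would pass to a limit $X_\zeta$ at the cores, of dimension $4n\ge8$. The covariant derivative of any Killing field of $X_\zeta$ would then lie in $\mf{sp}(n)\oplus\mf{sp}(1)$, whose non-zero elements have rank at least four. But the covariant derivative of the Killing field $\zeta$ has rank two along $\{t=0\}$. This proves (iii).

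For the last claim, recall that a nilpotent subgroup of Hirsch length at least two in a relatively hyperbolic group is conjugate into a peripheral subgroup. The maximal such subgroups of $\bar\Gamma$ are thus the conjugates of the $\bar\Gamma_j$. It suffices to show that the rational Lie algebra $\mf n_\Q/\Q\log\gamma_1$ of $\bar\Gamma_1$ has infinitely many isomorphism types as $\gamma_1$ varies.

For $\phi\in\mf z^*$, the Pfaffian of $\phi\circ\mu$ on $\mf n/\mf z$ is a rational polynomial in $\phi$. By \eqref{eq:Htype} it is proportional to $|\phi|^{p/2}$. Hence some multiple $Q$ of the Euclidean form on $\mf z$ is rational. Through its own Pfaffian, the quotient algebra determines the restriction of $Q$ to $(\log\gamma_1)^\perp$ up to rational similarity. This subspace has even dimension, so the discriminant
\[
\operatorname{disc}(Q)\,Q(\log\gamma_1)\in\Q^*/(\Q^*)^2
\]
is an invariant of $\bar\Gamma_1$. A non-degenerate rational form of rank at least two represents infinitely many square classes, which completes the proof.
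\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:higherrank}]
The group $G$ is simple of rank at least two and has trivial center. By the theorems of Margulis \cite{Mar91}, $\Gamma$ is arithmetic and each of its non-trivial normal subgroups has finite index. This proves the first claim.

The adjoint representation embeds $\Gamma$ in $\mathrm{GL}(\dim\mf g,\Z)$. For a prime $k$, let $\Gamma(k)$ be the kernel of reduction modulo $k$. Fix primitive slopes $\gamma_j$. They are non-trivial unipotent elements, so for large $k$ their images in $\Gamma/\Gamma(k)$ have order exactly $k$. Let $M_k$ be the filling along the slopes $\gamma_j^k$. Its orbifold fundamental group maps onto $\Gamma/\Gamma(k)$, and this map is injective on all local groups. The universal orbifold cover $\widetilde M_k$ is therefore a manifold, and it is closed by the first claim. For large $k$ it is Einstein, with curvature bounded independently of $k$, by Theorem~\ref{thm:main}.

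Let $\Omega\subset X$ be a metric ball. Its image in $M$ is relatively compact, and there the Einstein metrics converge to the symmetric one. For large $k$, the ball $\Omega$ embeds in $\Gamma(k)\backslash X$, and hence in the cover of $M_k$ with group $\Gamma/\Gamma(k)$. Being simply connected, it lifts to an embedded ball in $\widetilde M_k$. Thus $\widetilde M_k$ converges to $X$ in the smooth pointed sense.
\end{proof}

\end{document}
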